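\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\title{$L^p$ norms, random metrics, and the logarithmic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We go beyond logarithmic improvements of Sogge's $L^p$ bounds for almost every negatively curved metric in a conformal class. When the conformal factor is a Gaussian field of large finite regularity, all eigenfunctions almost surely satisfy these bounds with a power saving, for every $p>2$. For suitable smooth fields the saving exceeds every power of the logarithm. The proof rests on a bound for quantum return amplitudes that holds far beyond the Ehrenfest time.
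\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\geq2$, and let $g$ be a Riemannian metric on $M$. We consider solutions of
$$-\Delta_g\psi_\lambda=\lambda\psi_\lambda,\qquad \|\psi_\lambda\|_{L^2}=1 .$$
Sogge \cite{So88} proved that $\|\psi_\lambda\|_{L^p}\leq C\lambda^{\gamma(p)}$ for $\lambda\geq 1$, where
$$\gamma(p)=\max\left\{\frac{d-1}{4}\Big(\frac12-\frac1p\Big),\ \frac{d-1}{4}-\frac{d}{2p}\right\}.$$
The two expressions agree at $p_c=\frac{2(d+1)}{d-1}$. In negative curvature, Hezari and Rivi\`ere \cite{HR} improved this to
\begin{equation}\label{e:HR}
\|\psi_\lambda\|_{L^p}\leq C\Big(\frac{\lambda}{(\log\lambda)^K}\Big)^{\gamma(p)},\qquad K<\frac1d,
\end{equation}
along a full density subsequence of any eigenbasis. The best bound known today saves $(\log\lambda)^{-1/2}$, and this is all that spectral windows of width $1/\log\lambda$ can give. In this article we obtain much larger savings, for the whole sequence of eigenfunctions, at the price of discarding a null set of metrics.

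Our metrics are chosen as in \cite{CJW}. Fix a smooth metric $g_0$ and a real orthonormal basis $(e_j)$ with $-\Delta_{g_0}e_j=\nu_je_j$. Given weights $c_j>0$ and independent standard Gaussian variables $\xi_j$, set
\begin{equation}\label{e:model}
f=\sum_jc_j\xi_je_j,\qquad g_f=e^{2f}g_0 .
\end{equation}
The metric $g_f$ is drawn once and does not depend on $\lambda$. We write $\mathbf P$ for the law of $f$, and for $\Lambda\geq1$ we put
$$\cG_\Lambda=\{f:\ \|f\|_{C^3}\leq\Lambda,\ \text{the sectional curvatures of $g_f$ are}\leq-1/\Lambda\}.$$
If $g_0$ is negatively curved and $\Lambda$ is large, then $\cG_\Lambda$ is a $C^3$ neighborhood of $0$. Its probability tends to $1$ when the weights of a $C^3$ field are multiplied by a constant $\eps_0\to0$.

\subsection{$L^p$ norms}

Our first result is a power saving.

\begin{theo}\label{t:power}
For every $\Lambda\geq1$ there exist $s_0,\kappa>0$ with the following property. Let $s\geq s_0$, $\eps_0>0$ and $c_j=\eps_0(1+\nu_j)^{-s}$, so that almost surely $f\in C^k$ for all $k<2s-d$. Then, for almost every $f\in\cG_\Lambda$, there is $C>0$ such that every eigenfunction of $g_f$ with $\lambda\geq1$ satisfies
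$$\|\psi_\lambda\|_{L^p(M)}\leq C\lambda^{(1-\kappa/s)\gamma(p)},\qquad 2<p\leq\infty .$$
\end{theo}

For smooth metrics we have the following.

\begin{theo}\label{t:smooth}
Let $0<\theta<1$, $\eps_0>0$ and $c_j=\eps_0\exp(-(\log(2+\nu_j))^{1/\theta})$, so that $f$ is almost surely smooth. For almost every $f$ such that $g_f$ is negatively curved, there are $c,C>0$ such that every eigenfunction of $g_f$ with $\lambda\geq2$ satisfies
$$\|\psi_\lambda\|_{L^p(M)}\leq C\Big(\frac{\lambda}{\exp(c(\log\lambda)^\theta)}\Big)^{\gamma(p)},\qquad 2<p\leq\infty .$$
In particular, \eqref{e:HR} holds for every $K>0$ and for all eigenfunctions.
\end{theo}

Since $\mathbf P$ charges every neighborhood of $0$, these metrics are $C^\infty$ dense among the negatively curved ones. Both theorems are cases of one statement. For large $\lambda$, let $R(\lambda)$ be the largest integer $R\leq\lambda$ such that $c_j\geq\lambda^{-1/4}$ whenever $\nu_j\leq R$. This is a nondecreasing function.

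\begin{theo}\label{t:main}
Let $\Lambda\geq1$. There exist $k_0,A,\kappa>0$, depending only on $(M,g_0)$ and $\Lambda$, with the following property. Suppose that $f\in C^{k_0}$ almost surely and that $R(\lambda)\geq(\log\lambda)^A$ for large $\lambda$. Then, for almost every $f\in\cG_\Lambda$, there is $C>0$ such that, for all large $\lambda$ and all $2\leq p\leq\infty$,
$$\Big\|\mathbf 1_{[\sqrt\lambda,\sqrt\lambda+1/R(\lambda)]}\big(\sqrt{-\Delta_{g_f}}\big)\Big\|_{L^2\to L^p}\leq C\Big(\frac{\lambda}{R(\lambda)^\kappa}\Big)^{\gamma(p)} .$$
\end{theo}

Indeed, $R(\lambda)\geq c\lambda^{1/(4s)}$ in Theorem \ref{t:power} and $R(\lambda)\geq\exp(c(\log\lambda)^\theta)$ in Theorem \ref{t:smooth}. Moreover, every smooth $f$ with $g_f$ negatively curved lies in $\cG_\Lambda$ for some integer $\Lambda$.

Let us compare with what is known. The bound $C_p\lambda^{\gamma(p)}(\log\lambda)^{-1/2}$ holds for all eigenfunctions in negative curvature. It is due to B\'erard \cite{Be} for $p=\infty$, to Hassell and Tacy \cite{HT} for $p>p_c$, and to Huang and Sogge \cite{HS} for $2<p\leq p_c$, following work of Blair and Sogge \cite{BS}. Zhang \cite{Zh} recently extended it to Anosov geodesic flows. It is sharp for windows of width $1/\log\lambda$ \cite{HS}. Theorems \ref{t:power} and \ref{t:smooth} improve on it for every $p>2$. Power savings are known for Hecke--Maass forms on arithmetic surfaces, see for instance \cite{IS,HH}. To our knowledge, none was known for a fixed metric of variable negative curvature.

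\begin{rema}
Our statements are almost sure ones. They give nothing for a prescribed metric, such as a hyperbolic one, and for the class of \emph{all} negatively curved metrics we do not improve on \cite{HS}. The exponent $\kappa$ is small, and we have not tried to optimize it.
\end{rema}

\textbf{Comments on other random settings}. The closest earlier result is that of Ingremeau and Vogel \cite{IV}. They obtain a power saving in $L^\infty$ for a random pseudodifferential perturbation of the Laplacian in negative curvature. Their operator depends on the semiclassical parameter and is not the Laplacian of a metric. Kim and Tao \cite{KT} prove polynomial bounds on random covers of large degree, at bounded energy. For typical metrics on a fixed manifold, Sogge and Zelditch \cite{SZ} obtained an $o(1)$ gain in $L^\infty$, and Canzani and Galkowski \cite{CG} a logarithmic gain in the Weyl law.

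\subsection{Spectral clusters}

The square of the $L^2\to L^\infty$ norm of a spectral projector is the supremum of its kernel on the diagonal. Integrating over $M$ gives the following consequence.

\begin{coro}
In the setting of Theorem \ref{t:main}, the operator $\sqrt{-\Delta_{g_f}}$ has at most $C(\lambda/R(\lambda)^\kappa)^{(d-1)/2}$ eigenvalues in $[\sqrt\lambda,\sqrt\lambda+1/R(\lambda)]$.
\end{coro}

B\'erard's Weyl law \cite{Be} gives $C\lambda^{(d-1)/2}/\log\lambda$ for this number. In \cite{HR} the $L^p$ bounds were also applied to lower bounds for nodal sets. We do not pursue this, since Logunov \cite{Lo} has proved the optimal lower bound on every smooth closed manifold.

\subsection{Outline of the proof}

At a given frequency, a tiny conformal change acts like a potential. By the Cameron--Martin formula, we may insert such a potential almost without changing the law of the metric. We take a sum of bumps on a sparse family of small balls, with independent Cauchy coefficients. As in Lloyd's model \cite{Ll}, averaging over one coefficient then amounts exactly to making the corresponding ball absorbing.

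We follow a given state for a logarithmic time. At each step we reveal the coefficients of the few balls that receive a sizable part of its mass, and we average over the others. The averaged state dies out, because the revealed balls are too few to trap it. The fluctuation around the average is small even at much later times. The reason is that a return amplitude is a function of low degree in the coefficients, and that it has only nonnegative frequencies. This gives an exponentially small failure probability for each test state. We conclude by showing that the $L^{p_c}$ norm can be detected with few test states.

Several ingredients come from elsewhere. Revealing heavy variables, and tracking which variables a quantum evolution has visited, are ideas from quantum query complexity \cite{BBBV,AA,BSW,Zha}; no theorem from that field is used. The decay of the averaged state is a variant of the hyperbolic dispersion estimates of \cite{An,AN,NZ}. The count of test states combines Maurey's empirical method \cite{Pi} with a splitting of the spectral projector used in \cite{Bo91,So17}. Entropy bounds were combined with restriction estimates for random potentials in \cite{Bo02,CM}.

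Section \ref{s:return} contains the estimate for a single test state, and Section \ref{s:proof} deduces Theorem \ref{t:main} from it. The dispersion estimate is proved in Appendix \ref{a:disp}.

\begin{rema}
From now on we use the semiclassical parameter $\hbar$, which plays the role of $\lambda^{-1/2}$. Norms without a subscript are $L^2$ norms or operator norms on $L^2$.
\end{rema}

\section{Non-concentration under small scale perturbations}\label{s:return}

Fix $\Lambda,\Lambda'\geq1$. Let $\cK$ be the set of \emph{smooth} metrics $g_f$ with $f\in\cG_{2\Lambda}$ and $\|f\|_{C^{k_0}}\leq2\Lambda'$. We call a constant \emph{structural} if it depends only on $(M,g_0)$ and $\Lambda$. The constants $c,C$, and the required smallness of $\hbar$, may also depend on $\Lambda'$, but not on $g\in\cK$. The classical estimates that we quote involve a fixed number of derivatives of the metric, so they are uniform on $\cK$ when $k_0$ is large.

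We work with parameters
\begin{equation}\label{e:param}
|\log\hbar|^A\leq R\leq\hbar^{-2},\qquad r=R^{-\delta},\qquad\Gamma=r^{-\alpha}.
\end{equation}
The structural constants $\alpha,k_0,\delta,A$ are chosen in this order. The number $\alpha\in(0,1/10)$ is fixed in Appendix \ref{a:disp}. We write $\cO(r^{-*})$ for a quantity bounded by $Cr^{-n}$, with $n$ structural and independent of $\delta$ and $A$. Only finitely many such quantities occur, so we can choose $\delta$, and then $A$, such that
\begin{equation}\label{e:conv}
\cO(r^{-*})\leq R^{1/8}\leq\hbar^{-1/4},\qquad|\log\hbar|\leq\Gamma^{1/(32(d+1))}.
\end{equation}

In negative curvature the injectivity radius is half the length of the shortest noncontractible loop. Hence there is a structural $\ell\in(0,1)$ such that it exceeds $100\ell$ for all $g\in\cK$. Balls $B(x,r)$ are always taken for $g_0$. We fix a ball $B$, of structural radius, such that the concentric ball $5B$ has $g$-diameter at most $\ell/8$ for all $g\in\cK$.

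\begin{lemm}\label{l:balls}
There are points $x_1,\dots,x_Q\in M\setminus4B$, with $Q\leq r^{-d}$, such that for every $g\in\cK$:
\begin{enumerate}
\item[(i)] each geodesic arc of length $2\ell$ meets at most $\Gamma$ of the balls $B(x_k,2r)$;
\item[(ii)] each geodesic arc of length $\ell/4$ meets one of the balls $B(x_k,r/2)$.
\end{enumerate}
\end{lemm}

\begin{proof}
As $g$ ranges over $\cK$, the arcs of either length form a bounded subset of $C^{k_0}([0,1],M)$. By the Kolmogorov--Tikhomirov bound \cite{KoTi}, this set has an $r/4$-net for the uniform distance with at most $\exp(Cr^{-1/k_0})$ elements. This is at most $\exp(C\Gamma^{1/3})$ if $k_0\geq3/\alpha$.

Choose $Q=\lceil\Gamma^{1/2}r^{1-d}\rceil$ independent uniform points in $M\setminus4B$. The number of points within $3r$ of a given arc of length $2\ell$ is binomial with mean at most $C\Gamma^{1/2}$. It therefore exceeds $\Gamma$ with probability at most $e^{-\Gamma}$. An arc of length $\ell/4$ is minimizing, so it has a subarc of length $\ell/16$ outside $5B$. Its $r/4$-neighborhood thus contains no point with probability at most $\exp(-c\Gamma^{1/2})$. A union bound over the nets finishes the proof.
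\end{proof}

Choose $b_k\in C_c^\infty(B(x_k,2r);[0,1])$, equal to $1$ on $B(x_k,r)$, with $\|b_k\|_{C^n}\leq C_nr^{-n}$. These functions do not depend on $g$, and they vanish on $3B$. For $z\in\mathbb C^Q$ put $W_z=\sum_kz_kb_k$. Let $\omega=(\omega_1,\dots,\omega_Q)$ consist of independent Cauchy variables of scale $r^{-2}$, so that
\begin{equation}\label{e:cauchy}
\E\,e^{-i\theta\omega_k}=e^{-\theta r^{-2}}\qquad(\theta\geq0).
\end{equation}
We denote their law by $\PP$. The event $\Omega=\{\max_k|\omega_k|\leq r^{-d-3}\}$ has probability at least $1-Qr^{d+1}\geq1/2$.

Fix $g\in\cK$ and let $H=-\hbar^2\Delta_g/2$. We study functions $\psi$ such that
\begin{equation}\label{e:QM}
\|(H+\hbar W_\omega-\tfrac12)\psi\|\leq\hbar\Gamma^{-2}\|\psi\| .
\end{equation}
The main result of this section is the following.

\begin{prop}\label{p:iso}
Let $g\in\cK$ and $\|v\|\leq1$. For all $\omega\in\Omega$ outside a set of probability at most $e^{-\Gamma}$, every $\psi$ satisfying \eqref{e:QM} obeys
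$$|\la\psi,v\ra|\leq C\Gamma^{-1/4}\|\psi\| .$$
\end{prop}

\subsection{Hyperbolic dispersion}

We call $z\in\mathbb C^Q$ \emph{admissible} if $\operatorname{Im}z_k\leq0$ and $|z_k|\leq r^{-d-3}$ for all $k$. For such $z$ we set
$$U(t)=e^{-itH/\hbar},\qquad U_z=e^{-i\ell(H/\hbar+W_z)} .$$
The operator $U_z$ is a contraction, and it is unitary for real $z$. Fix $\chi\in C_c^\infty((1/8,2);[0,1])$ equal to $1$ on $[1/4,1]$. Curvature enters only through the next statement, which is proved in Appendix \ref{a:disp}.

\begin{prop}\label{p:disp}
There is a structural constant $A_0$ such that the following holds with $m=\lceil A_0|\log\hbar|\rceil$. Let $E\subset\{1,\dots,Q\}$ with $\sharp E\leq\Gamma^{12}$. Let $z^0,\dots,z^{m-1}$ be admissible, with $z^n_k=-ir^{-2}$ for all $n$ and all $k\notin E$. Then
$$\|U_{z^{m-1}}\cdots U_{z^0}\chi(H)\|\leq C\hbar .$$
\end{prop}

Note that $m\leq\Gamma^{1/2}$ by \eqref{e:conv}.

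\subsection{A model for the propagator}

We use the anti-Wick quantization, defined in charts and glued with a quadratic partition of unity, as in \cite{CdV}. It has the form
$$\Op(\sigma)=\int_{T^*M}\sigma(\rho)\,\mathsf P_\rho\,d\rho,$$
where the operators $\mathsf P_\rho\geq0$ are locally bounded in $\rho$ and $\int\mathsf P_\rho\,d\rho\leq\mathrm{Id}$. For compactly supported symbols it agrees with the usual quantizations up to $\cO(\hbar)$ times a $C^n$ norm of the symbol, with $n=n(d)$. The measure $\mu_v=\la\mathsf P_\rho v,v\ra d\rho$ has mass at most $\|v\|^2$. If $\sigma$ vanishes outside a set $T$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:CS}
|\la\Op(\sigma)v,v'\ra|\leq\|\sigma\|_\infty\,\mu_v(T)^{1/2}\mu_{v'}(T)^{1/2}.
\end{equation}

Let $G^t$ be the Hamiltonian flow of $|\xi|_g^2/2$, and regard $\chi$ as the function $\chi(|\xi|_g^2/2)$ on $T^*M$. Put
$$\beta_k=\int_0^\ell b_k\circ G^t\,dt\geq0,\qquad T_k=\{\rho\in\operatorname{supp}\chi:\ \beta_k(\rho)>0\}.$$
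On $\operatorname{supp}\chi$ the speed is at most $2$, so Lemma \ref{l:balls}(i) gives
\begin{equation}\label{e:overlap}
\sum_k\mathbf 1_{T_k}\leq\Gamma .
\end{equation}
For every $z$ with $\operatorname{Im}z_k\leq0$ for all $k$, admissible or not, define
$$V_z=U(\ell)\Op(\chi e^{-iz\cdot\beta}).$$
By \eqref{e:CS}, this is a contraction.

\begin{lemm}\label{l:model}
Let $z^0,\dots,z^{j-1}$ be admissible, with $j\leq\Gamma$. If $\chi(H)v=v$ and $\|v\|\leq1$, then
$$\|V_{z^{j-1}}\cdots V_{z^0}v-U_{z^{j-1}}\cdots U_{z^0}v\|\leq\hbar^{1/2}.$$
\end{lemm}

\begin{proof}
Let $z$ be admissible and $\sigma_t=\chi\exp(-i\int_0^tW_z\circ G^{t'}dt')$ for $0\leq t\leq\ell$. Any fixed number of derivatives of $W_z$ and $\sigma_t$ are $\cO(r^{-*})$. Egorov's theorem for bounded times and the product formula \cite{Zw} give
\begin{align*}
&(i\partial_t-H/\hbar-W_z)\,U(t)\Op(\sigma_t)\\
&\qquad=U(t)\big[\Op((W_z\circ G^t)\sigma_t)-U(-t)W_zU(t)\Op(\sigma_t)\big]=\hbar\,\cO(r^{-*}).
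\end{align*}
We also have $\Op(\sigma_0)=\chi(H)+\cO(\hbar)$ and $\|[W_z,\chi(H)]\|=\hbar\,\cO(r^{-*})$. By Duhamel's formula,
$$\|V_z-U_z\chi(H)\|+\|[U_z,\chi(H)]\|\leq\eta,\qquad\eta=\hbar\,\cO(r^{-*}).$$
Put $u_n=U_{z^{n-1}}\cdots U_{z^0}v$. Then $\|\chi(H)u_n-u_n\|\leq n\eta$, and so $\|V_{z^n}u_n-u_{n+1}\|\leq(n+1)\eta$. The total error is at most $\Gamma^2\eta\leq\hbar^{1/2}$.
\end{proof}

\subsection{Functions of low degree}

Let $\cA_n$ be the space of functions
$$F(\omega)=\int e^{-i\omega\cdot\theta}\,d\nu(\theta),$$
where $\nu$ is a finite complex measure carried by the points $\theta\in[0,\infty)^Q$ with at most $n$ nonzero coordinates. Clearly $\cA_n\cA_{n'}\subset\cA_{n+n'}$. Let $\E_k$ denote integration in $\omega_k$ alone. By \eqref{e:cauchy}, applying $\E_k$ to such a function amounts to setting $\omega_k=-ir^{-2}$. In particular,
\begin{equation}\label{e:mult}
\E_k(FF')=(\E_kF)(\E_kF')\qquad(F,F'\in\cA_n).
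\end{equation}

\begin{lemm}\label{l:square}
Let $X_1,\dots,X_Q\in\cA_n$ satisfy $\E_kX_k=0$ for each $k$. Then, for every integer $q\geq1$,
$$\E\Big|\sum_kX_k\Big|^{2q}\leq(qn)^q\,\E\Big(\sum_k|X_k|^2\Big)^q .$$
\end{lemm}

\begin{proof}
We use the orthogonal (Hoeffding) decomposition $F=\sum_SF_S$, where
$$F_S=\prod_{k\in S}(1-\E_k)\prod_{k\notin S}\E_k\,F,\qquad S\subset\{1,\dots,Q\}.$$
For $\mathbf k=(k_1,\dots,k_q)$, let $Y^{\mathbf k}=X_{k_1}\cdots X_{k_q}$. Since $Y^{\mathbf k}\in\cA_{qn}$, we have $Y^{\mathbf k}_S=0$ when $\sharp S>qn$. By \eqref{e:mult}, $Y^{\mathbf k}$ is annihilated by each of $\E_{k_1},\dots,\E_{k_q}$, so $Y^{\mathbf k}_S=0$ unless $\mathbf k\in S^q$. Therefore
$$\E\Big|\sum_{\mathbf k}Y^{\mathbf k}\Big|^2=\sum_{\sharp S\leq qn}\E\Big|\sum_{\mathbf k\in S^q}Y^{\mathbf k}_S\Big|^2\leq(qn)^q\sum_{\mathbf k}\E|Y^{\mathbf k}|^2,$$
which is the stated inequality.
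\end{proof}

\subsection{Proof of Proposition \ref{p:iso}}

If $\omega\in\Omega$ and \eqref{e:QM} holds, then $\|(H-\frac12)\psi\|=\hbar\,\cO(r^{-*})\|\psi\|$. Replacing $v$ by $\mathbf 1_{[1/4,1]}(H)v$ thus changes $\la\psi,v\ra$ by at most $\hbar^{1/2}\|\psi\|$. So we may assume that $\chi(H)v=v$.

\subsubsection{Revealing the heavy balls}

Start from $v_0=v$ and $E_{-1}=\emptyset$. For $0\leq n<m$, define
$$E_n=E_{n-1}\cup\{k:\ \mu_{v_n}(T_k)\geq\Gamma^{-10}\},$$
$$z^n_k=\begin{cases}\omega_k&\text{if }k\in E_n,\\-ir^{-2}&\text{if }k\notin E_n,\end{cases}\qquad\qquad v_{n+1}=V_{z^n}v_n .$$
By \eqref{e:overlap}, each step adds at most $\Gamma^{11}$ indices, so $\sharp E_{m-1}\leq\Gamma^{12}$. On $\Omega$ the vectors $z^n$ are admissible. Proposition \ref{p:disp} and Lemma \ref{l:model} then give
\begin{equation}\label{e:dead}
\|v_m\|\leq2\hbar^{1/2}\qquad(\omega\in\Omega).
\end{equation}

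For a fixed set $E$, an induction on $n$ shows that the event $\{E_n=E\}$ depends only on $(\omega_k)_{k\in E}$, and that on this event so does $v_n$. Hence, conditionally on $E_n$ and $(\omega_k)_{k\in E_n}$, the vector $v_n$ is fixed and the remaining $\omega_k$ are independent Cauchy variables. We do not condition on $\Omega$ here.

\subsubsection{Return amplitudes}

Let $m\leq j\leq\Gamma$. By telescoping,
\begin{equation}\label{e:tele}
\la V_\omega^jv,v\ra=\la V_\omega^{j-m}v_m,v\ra+\sum_{n<m}Z_{n,j},\qquad Z_{n,j}=\la V_\omega^{j-n-1}(V_\omega-V_{z^n})v_n,v\ra .
\end{equation}
Fix $n$, and condition on $E_n$ and $(\omega_k)_{k\in E_n}$. We have $e^{-i\omega\cdot\beta}-e^{-iz^n\cdot\beta}=\sum_{k\notin E_n}\sigma_k$, where
$$\sigma_k=\big(e^{-i\omega_k\beta_k}-e^{-r^{-2}\beta_k}\big)\prod_{l<k}e^{-iz^n_l\beta_l}\prod_{l>k}e^{-i\omega_l\beta_l}.$$
Thus $Z_{n,j}=\sum_{k\notin E_n}X_k$, with
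$$X_k=\la V_\omega^{j-n-1}U(\ell)\Op(\chi\sigma_k)v_n,v\ra .$$

Write each factor $\Op$ as an integral over $\operatorname{supp}\chi$. By \eqref{e:overlap}, each $\beta(\rho)$ has at most $\Gamma$ nonzero coordinates. Hence $X_k\in\cA_{\Gamma^2}$, as a function of the unrevealed variables. Moreover $\E_kX_k=0$, because $\sigma_k$ vanishes when $\omega_k=-ir^{-2}$.

Let $v'=U(-\ell)(V_\omega^*)^{j-n-1}v$. This vector has norm at most $1$ and does not depend on $k$. Since $|\chi\sigma_k|\leq2\cdot\mathbf 1_{T_k}$, we deduce from \eqref{e:CS}, \eqref{e:overlap} and the definition of $E_n$ that, for every $\omega$,
$$\sum_{k\notin E_n}|X_k|^2\leq4\sum_{k\notin E_n}\mu_{v_n}(T_k)\mu_{v'}(T_k)\leq4\Gamma^{-9}.$$
We apply Lemma \ref{l:square} with $q=\lfloor\Gamma\rfloor$ and then remove the conditioning. This yields
$$\|Z_{n,j}\|_{L^{2q}(\PP)}\leq(\Gamma^3\cdot4\Gamma^{-9})^{1/2}=2\Gamma^{-3}.$$
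By the inequalities of Minkowski and Markov,
$$\PP\Big(\Big|\sum_{n<m}Z_{n,j}\Big|>\Gamma^{-1}\Big)\leq(2/\Gamma)^{2q}\leq e^{-2\Gamma}.$$
Now take the union over $j$, and use \eqref{e:dead}, \eqref{e:tele} and Lemma \ref{l:model}. For $\omega\in\Omega$ outside a set of probability at most $e^{-\Gamma}$, we obtain
\begin{equation}\label{e:return}
|\la U_\omega^jv,v\ra|\leq C\Gamma^{-1}\qquad\text{for all }m\leq j\leq\Gamma .
\end{equation}

\subsubsection{Averaging in time}

Let $\widetilde U=e^{i\ell/(2\hbar)}U_\omega$, which is unitary, and let $\bar v=q^{-1}\sum_{0\leq j<q}\widetilde U^jv$. By \eqref{e:return},
$$\|\bar v\|^2\leq2m/q+C\Gamma^{-1}\leq C\Gamma^{-1/2}.$$
If $\psi$ satisfies \eqref{e:QM}, then $\|\widetilde U^{-j}\psi-\psi\|\leq j\Gamma^{-2}\|\psi\|$. Hence
$$|\la\psi,v\ra|\leq|\la\psi,\bar v\ra|+\Gamma^{-1}\|\psi\|\leq C\Gamma^{-1/4}\|\psi\| .$$
This proves Proposition \ref{p:iso}.

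\section{Proof of the main results}\label{s:proof}

We first build a small family of test states. We then bound the $L^{p_c}$ norm on $B$ for the random potential, and finally we transfer this bound to the random metric.

\subsection{Detecting the $L^{p_c}$ norm with few states}

Let $g\in\cK$, $P=\sqrt{-\Delta_g}$ and $\Pi_\mu=\mathbf 1_{[\mu,\mu+1)}(P)$. We use Sogge's estimates \cite{So88}:
\begin{equation}\label{e:sogge}
\|\Pi_\mu\|_{L^2\to L^{p_c}}\leq C(2+\mu)^{1/p_c},\qquad\|\Pi_\mu\|_{L^2\to L^\infty}\leq C(2+\mu)^{\frac{d-1}2}.
\end{equation}
Fix a Schwartz function $\varrho\geq0$ with $\varrho\geq1$ on $[0,1]$ and $\operatorname{supp}\hat\varrho\subset(-\ell,\ell)$. For $\mu\geq2$ and every $s>0$, there is a splitting
\begin{equation}\label{e:split}
\varrho(P-\mu)=A_s+B_s,\qquad\|A_s\|\leq Cs,\qquad|B_s(x,y)|\leq C(\mu/s)^{\frac{d-1}2}.
\end{equation}
For $s\geq1$ take $B_s=0$, and for $s\leq1/\mu$ take $A_s=0$. Otherwise, $A_s$ is obtained by cutting off $\frac1{2\pi}\int\hat\varrho(t)e^{it(P-\mu)}dt$ smoothly to $|t|\leq s$. The bound on $B_s$ is then the classical short time kernel estimate, see \cite[Chapter 5]{SoB} and \cite{So17}. In all cases $B_s$ is a function of $P$ that decays rapidly on the scale $\mu$, uniformly in $s$. Its kernel is therefore Lipschitz with constant $\mu^C$.

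\begin{lemm}\label{l:net}
Let $\mu$ be large and $\mu^{-1/p_c}\leq\eps\leq1$. There is a finite set $\cU_\mu$ of unit vectors, with
$$\log\sharp\,\cU_\mu\leq C\eps^{-2(d+1)}(\log\mu)^2,$$
such that, for all $\|u\|\leq1$,
$$\|\Pi_\mu u\|_{L^{p_c}}\leq C\mu^{1/p_c}\log\mu\,\Big(\eps+\max_{v\in\cU_\mu}|\la u,v\ra|\Big).$$
\end{lemm}

\begin{proof}
For dyadic $a\in[\mu^{-d-1},2\operatorname{vol}(M)]$, let $\mathcal W_a$ be the set of functions $w$ with $|w|\leq1$ that vanish outside a set of measure at most $a$. Let $p_c'$ be the dual exponent, and put
$$s_a=\big(a\mu^{\frac{d-1}2}\big)^{\frac2{d+1}},\qquad s=\eps^2s_a,\qquad\eta=\eps^{d+1},\qquad b=(\mu/s)^{\frac{d-1}2}.$$
One checks that $as_a=\mu^{2/p_c}a^{2/p_c'}$ and $\eta ab=s$.

We claim that $\mathcal W_a$ can be divided into at most $\exp(C\eta^{-2}(\log\mu)^2)$ classes such that
\begin{equation}\label{e:class}
\|B_s(w-w')\|_{L^\infty}\leq C\eta ab
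\end{equation}
whenever $w$ and $w'$ are in the same class. For $s\geq1$ there is nothing to prove, so assume $s<1$, and hence $b\geq1$. Given $w\in\mathcal W_a$, we can write $a^{-1}B_sw(x)$ as the expectation of $\zeta B_s(x,Y)$, for a random pair $(\zeta,Y)\in\mathbb C\times M$ with $|\zeta|\leq1$. Take $n=\lceil C\eta^{-2}\log\mu\rceil$ independent copies of this pair. Apply Hoeffding's inequality at each point of a $\mu^{-C}$-net of $M$, and use the Lipschitz bound. We find values $(\zeta_l,y_l)$ such that
$$\sup_x\Big|a^{-1}B_sw(x)-\frac1n\sum_{l=1}^n\zeta_lB_s(x,y_l)\Big|\leq C\eta b .$$
By the Lipschitz bound again, we may move the $(\zeta_l,y_l)$ to a fixed $\mu^{-C}$-net. There are then at most $\mu^{Cn}$ possible sums. Classifying $w$ by its sum proves the claim.

For $w,w'$ in the same class, \eqref{e:split} and \eqref{e:class} give
$$\|\Pi_\mu(w-w')\|^2\leq\la\varrho(P-\mu)(w-w'),w-w'\ra\leq C(sa+\eta a^2b)\leq C\eps^2as_a .$$
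By the dual form of \eqref{e:sogge}, we also have $\|\Pi_\mu w'\|^2\leq Cas_a$. Choose one $w'$ in each class, for each $a$, and let $\cU_\mu$ consist of the nonzero vectors $\Pi_\mu w'$, normalized. With $F=\Pi_\mu u$ and $\eps'=\eps+\max_{v\in\cU_\mu}|\la u,v\ra|$, we obtain
\begin{equation}\label{e:weak}
|\la F,w\ra|\leq C\eps'\mu^{1/p_c}a^{1/p_c'}\qquad(w\in\mathcal W_a).
\end{equation}

By \eqref{e:sogge}, $|F|^{p_c}\leq C\mu^{d+1}$. So only $\cO(\log\mu)$ of the sets $S_j=\{2^j<|F|\leq2^{j+1}\}$, $j\geq0$, are nonempty. The set $\{|F|\leq1\}$, and each $S_j$ of measure less than $\mu^{-d-1}$, contributes $\cO(1)$ to $\int|F|^{p_c}$. For any other $S_j$, apply \eqref{e:weak} with $w=\mathbf 1_{S_j}F/|F|$ and $a/2<\operatorname{vol}(S_j)\leq a$. This gives $2^j\operatorname{vol}(S_j)^{1/p_c}\leq C\eps'\mu^{1/p_c}$. Since $\eps'\mu^{1/p_c}\geq1$, summing over $j$ proves the lemma.
\end{proof}

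\subsection{$L^{p_c}$ estimates on the ball $B$}

\begin{prop}\label{p:local}
Let $g\in\cK$. For all $\omega\in\Omega$ outside a set of probability at most $e^{-\Gamma/2}$, every $\psi$ satisfying \eqref{e:QM} obeys
$$\|\psi\|_{L^{p_c}(B)}\leq C\hbar^{-1/p_c}\,\Gamma^{-1/(16(d+1)^2)}\|\psi\| .$$
\end{prop}

\begin{proof}
Put $\mu=1/\hbar$, $\eps=\Gamma^{-1/(8(d+1))}$ and $J=\eps^{-1/2}$. Fix $\zeta\in C_c^\infty(2B;[0,1])$ equal to $1$ on $B$. Consider the vectors $\zeta v$, where $v\in\cU_{\mu+j}$ and $j$ is an integer with $|j|\leq J$. They do not depend on $\omega$, and their number is at most $\exp(C\Gamma^{1/4}(\log\mu)^2)\leq e^{\Gamma/2}$. Outside a set of probability $e^{-\Gamma/2}$, the conclusion of Proposition \ref{p:iso} holds for all of them.

Let $\psi$ be a unit vector satisfying \eqref{e:QM}, and let $u=\zeta\psi$. Then $|\la u,v\ra|\leq C\Gamma^{-1/4}\leq C\eps$ for all the vectors $v$ above. Lemma \ref{l:net} gives
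$$\sum_{|j|\leq J}\|\Pi_{\mu+j}u\|_{L^{p_c}}\leq C\mu^{1/p_c}\eps^{1/2}\log\mu\leq C\mu^{1/p_c}\eps^{1/4},$$
where we used \eqref{e:conv}.

Next, $W_\omega$ vanishes on the support of $\zeta$, and $\|\hbar\nabla\psi\|\leq C$. Hence $\|(P^2-\mu^2)u\|\leq C\mu$, which implies $\sum_j(1+|j|)^2\|\Pi_{\mu+j}u\|^2\leq C$. By \eqref{e:sogge} and the Cauchy--Schwarz inequality,
$$\sum_{|j|>J}\|\Pi_{\mu+j}u\|_{L^{p_c}}\leq C\mu^{1/p_c}J^{\frac1{p_c}-\frac12}=C\mu^{1/p_c}\eps^{\frac1{2(d+1)}}.$$
Adding the two bounds proves the proposition.
\end{proof}

\subsection{From random potentials to random metrics}

Let $\kappa_0=1/(20(d+1)^2)$. Let $\cB=\cB(\hbar,R,B)$ be the set of $f\in\cG_\Lambda$, with $\|f\|_{C^{k_0}}\leq\Lambda'$, for which there is a unit vector
\begin{equation}\label{e:bad}
\psi\in\operatorname{Ran}\mathbf 1_{[\hbar^{-1}-\Gamma^{-3},\,\hbar^{-1}+\Gamma^{-3}]}\big(\sqrt{-\Delta_{g_f}}\big),\qquad\|\psi\|_{L^{p_c}(B)}\geq\hbar^{-1/p_c}\Gamma^{-\kappa_0}.
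\end{equation}
By elliptic regularity this set is closed in $C^{k_0}$, hence measurable.

\begin{prop}\label{p:bad}
If $c_j\geq\hbar^{1/2}$ whenever $\nu_j\leq R$, then $\mathbf P(\cB)\leq Ce^{-\Gamma/4}$.
\end{prop}

\begin{proof}
For $\omega\in\Omega$, let
$$\varphi_\omega=-\hbar\,\mathbf 1_{[0,R]}(-\Delta_{g_0})W_\omega .$$
This function does not depend on $f$. Sobolev embedding gives
\begin{equation}\label{e:shift}
\|\varphi_\omega\|_{C^{k_0}}=\hbar\,\cO(r^{-*}),\qquad\|\varphi_\omega+\hbar W_\omega\|_{L^\infty}\leq C\hbar R^{-1}\|W_\omega\|_{H^{d+2}}\leq\hbar R^{-1/2}.
\end{equation}
We first show that, for every fixed $f\in C^{k_0}$,
\begin{equation}\label{e:fibre}
\PP(\omega\in\Omega:\ f+\varphi_\omega\in\cB)\leq e^{-\Gamma/2}.
\end{equation}

We may assume that this event is not empty. By \eqref{e:shift}, there is then a smooth $f^\sharp$, depending only on $f$ and $\hbar$, with $g=g_{f^\sharp}\in\cK$ and $\|f-f^\sharp\|_{C^1}\leq\hbar^2$. Suppose that $f+\varphi_\omega\in\cB$, and let $\psi$ be as in \eqref{e:bad} for the metric $g'=g_{f+\varphi_\omega}$. We have $g'=e^{2\varphi}g$ with $\varphi=\varphi_\omega+f-f^\sharp$, so that
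$$\Delta_g=e^{2\varphi}\Delta_{g'}-(d-2)\nabla_g\varphi\cdot\nabla_g .$$
Here $\|(\hbar^2\Delta_{g'}+1)\psi\|\leq C\hbar\Gamma^{-3}$ and $\|\hbar\nabla\psi\|\leq C$. By \eqref{e:shift} and \eqref{e:conv},
$$\|\nabla\varphi\|_{L^\infty}\leq\Gamma^{-3},\qquad e^{2\varphi}=1-2\hbar W_\omega+\cO(\hbar\Gamma^{-3}).$$
It follows that $\|(H+\hbar W_\omega-\frac12)\psi\|\leq C\hbar\Gamma^{-3}$, and so $\psi$ satisfies \eqref{e:QM}. The $L^p$ norms for $g$ and $g'$ are comparable, and $\kappa_0<1/(16(d+1)^2)$. The lower bound in \eqref{e:bad} therefore forces $\omega$ into the exceptional set of Proposition \ref{p:local}. This proves \eqref{e:fibre}.

Now fix $\omega\in\Omega$ and put $t_j=c_j^{-1}\la\varphi_\omega,e_j\ra$. Only finitely many $t_j$ are nonzero, and $|t|^2\leq\hbar^{-1}\|\varphi_\omega\|^2\leq1$ by the assumption on the weights. Translating the Gaussian variables and using the Cauchy--Schwarz inequality, we get
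$$\mathbf P(\cB)=\int\mathbf 1_{\cB}(f+\varphi_\omega)\,e^{-t\cdot\xi-|t|^2/2}\,d\mathbf P\leq e^{1/2}\,\mathbf P(f+\varphi_\omega\in\cB)^{1/2}.$$
Square this inequality and integrate it over $\omega\in\Omega$. Fubini's theorem and \eqref{e:fibre} give $\frac12\mathbf P(\cB)^2\leq e\cdot e^{-\Gamma/2}$.
\end{proof}

\subsection{Conclusion}

Cover $M$ by finitely many balls $B$ as in Section \ref{s:return}. Let $\hbar^{-2}=n$ range over the large integers, and let $R$ range over the integers with $|\log\hbar|^A\leq R\leq R(n)$. Proposition \ref{p:bad} applies to each such pair. Since $\Gamma\geq(\log n)^2$ and $R\leq n$, the probabilities of the sets $\cB(\hbar,R,B)$ have a finite sum. We apply the Borel--Cantelli lemma for each integer $\Lambda'$. It shows that almost every $f\in\cG_\Lambda$, with $\Lambda'\geq\|f\|_{C^{k_0}}$, belongs to only finitely many of these sets.

Fix such an $f$. For large $\lambda$, take $n=\lceil\lambda\rceil$ and $R=R(\lambda)$. The window $[\sqrt\lambda,\sqrt\lambda+1/R]$ is contained in that of \eqref{e:bad}. Summing over the balls, we see that every $\psi$ with spectrum in this window satisfies
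$$\|\psi\|_{L^{p_c}(M)}\leq C\lambda^{\gamma(p_c)}R^{-\kappa_1}\|\psi\|,\qquad\kappa_1=\alpha\delta\kappa_0 .$$
Set $\kappa=4\kappa_1/(d-1)$, so that $\kappa\gamma(p)\leq\kappa_1$ for all $p$. Interpolation with $L^2$ gives Theorem \ref{t:main} for $p\leq p_c$.

For $p>p_c$, write $\psi=e^{\Delta_{g_f}/\lambda}\psi'$. The function $\psi'$ has spectrum in the same window, and $\|\psi'\|\leq C\|\psi\|$. The heat kernel bound
$$\|e^{\Delta_{g_f}/\lambda}\|_{L^{p_c}\to L^p}\leq C\lambda^{\frac d2(\frac1{p_c}-\frac1p)}=C\lambda^{\gamma(p)-\gamma(p_c)}$$
then completes the proof of Theorem \ref{t:main}, and hence of Theorems \ref{t:power} and \ref{t:smooth}.

\appendix

\section{Dispersion with absorbing balls}\label{a:disp}

This appendix proves Proposition \ref{p:disp}. We count the geodesics that escape absorption, and then we estimate the contribution of each geodesic by a WKB construction on the universal cover, in the spirit of \cite{Be,An,AN}. Put $a=(2\Lambda)^{-1/2}$, so that the sectional curvatures of $g$ are at most $-a^2$. Distances are measured with $g$.

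\subsection{Trapped geodesics}

We call a geodesic arc \emph{trapped} if, after arclength $2\ell$, it avoids all the balls $B(x_k,r/2)$ with $k\notin E$.

\begin{lemm}\label{l:count}
If the structural constant $\alpha$ is small enough, then for all $x,y\in M$ and $L\geq5\ell$, there are at most $CL\,\Gamma^{24}e^{aL/16}$ trapped arcs from $y$ to $x$ with length in $[5\ell,L]$.
\end{lemm}

\begin{proof}
The time $t$ map of the unit speed geodesic flow has Lipschitz constant at most $Ce^{C_1|t|}$, where $C_1$ is structural because it is controlled by the curvature. Put $\tau=|\log r|/(2C_1)$ and $t_j=2\ell+j\tau$ for $j\geq0$.

Let $\mathsf c$ be a trapped arc of length $L_{\mathsf c}$, parametrized by arclength. Consider each $j$ with $t_j+3\ell\leq L_{\mathsf c}$. By Lemma \ref{l:balls}(ii), the arc meets balls $B(x_{k_j},r/2)$ and $B(x_{k'_j},r/2)$, with $k_j,k_j'\in E$, at times
$$s_j\in[t_j,t_j+\ell],\qquad s'_j\in[t_j+2\ell,t_j+3\ell].$$
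We record the finite sequence of pairs $(k_j,k_j')$ and the integer $\lfloor L_{\mathsf c}/\ell\rfloor$. The number of possible records is at most
$$CL\,\Gamma^{24(L/\tau+1)}=CL\,\Gamma^{24}e^{48C_1\alpha L}.$$
We choose $\alpha$ so that $48C_1\alpha\leq a/16$. It remains to show that the record determines the arc.

Let $\mathsf c$ and $\bar{\mathsf c}$ have the same record, and extend both to complete geodesics. The short minimizing segments $\mathsf c|_{[s_j,s_j']}$ and $\bar{\mathsf c}|_{[\bar s_j,\bar s_j']}$ have endpoints within $Cr$ of each other. Hence their initial tangent vectors are also within $Cr$. It follows that
$$d(\mathsf c(s_j+t),\bar{\mathsf c}(\bar s_j+t))\leq Cr^{1/2}\leq\ell\qquad\text{for }|t|\leq\tau+4\ell .$$
Since $|s_j-\bar s_j|\leq\ell$, we get $d(\mathsf c(t),\bar{\mathsf c}(t))\leq4\ell$ for all $0\leq t\leq L_{\mathsf c}$. The lifts of the two arcs from a common lift of $y$ therefore end within $5\ell$ of each other. Both endpoints lie over $x$, so they coincide. In a Hadamard manifold this forces $\mathsf c=\bar{\mathsf c}$.
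\end{proof}

\subsection{A WKB solution on the universal cover}

The short time parametrix (Van Vleck's formula) says that, up to an operator of norm $\cO(\hbar)$, the kernel of $U(\ell)\chi(H)$ is
\begin{equation}\label{e:VV}
\hbar^{-d/2}e^{i\,d(x,y)^2/(2\ell\hbar)}\,\mathsf a(x,y).
\end{equation}
Here $\mathsf a$ is smooth, independent of $\hbar$, and supported in $\{\ell/2\leq d(x,y)\leq2\ell\}$. We propagate \eqref{e:VV} for fixed $y$.

Let $t_*=(m+1)\ell$, and let $W(t)=W_{z^n}$ for $(n+1)\ell\leq t<(n+2)\ell$. Lift $y$ and $W$ to the universal cover $\widetilde M$, and let $D$ be the distance to the lift of $y$. We work in the region $\ell\leq t\leq t_*$, $1/2\leq D/t\leq2$, and put
$$\phi=\frac{D^2}{2t},\qquad\cD=\partial_t+\nabla_{\nabla\phi}.$$
Then $\partial_t\phi+\frac12|\nabla\phi|^2=0$, and $\cD$ differentiates along the geodesic rays from $y$ on which $D/t$ is constant. The Hessian comparison theorem gives
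\begin{equation}\label{e:hess}
0\leq\nabla^2\phi\leq Cg,\qquad\Delta\phi=\frac{1+D\Delta D}{t}\geq\frac a2 .
\end{equation}
Define $\Theta,u_0,\dots,u_N$ by the transport equations
$$\cD\Theta=\tfrac12\Delta\phi+iW,\qquad\cD u_0=0,\qquad\cD u_j=\tfrac i2\,e^{\Theta}\Delta(e^{-\Theta}u_{j-1}).$$
At $t=\ell$ we take $\Theta=0$, $u_0=\mathsf a(\cdot,y)$ and $u_j=0$ for $j\geq1$. The $u_j$ are supported in the region above. A direct computation shows that $\widetilde\Psi=e^{i\phi/\hbar-\Theta}\sum_{j\leq N}\hbar^ju_j$ satisfies
\begin{equation}\label{e:resid}
\Big(i\partial_t+\frac\hbar2\Delta-W\Big)\widetilde\Psi=\frac{\hbar^{N+1}}2\,e^{i\phi/\hbar}\Delta(e^{-\Theta}u_N).
\end{equation}
By \eqref{e:hess} and $\operatorname{Im}W\leq0$, we have
\begin{equation}\label{e:decay}
\operatorname{Re}\Theta\geq\frac a4(t-\ell)+\int|\operatorname{Im}W|\geq0,
\end{equation}
where the integral is taken along the ray, from time $\ell$ to time $t$.

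We need bounds on spatial derivatives that do not grow exponentially in time. If $\cD F=F'$, then applying $\nabla^n$ and commuting derivatives gives
$$\cD\nabla^nF+\sum_{l=1}^nS_l\nabla^nF=\nabla^nF'+\mathcal E_n .$$
Here $S_l$ is $\nabla^2\phi$ acting on the $l$-th index. The term $\mathcal E_n$ is a sum of contractions of $\nabla^{n'}F$, $n'<n$, with derivatives of $\phi$ and of the curvature. Since $S_l\geq0$, the norm $|\nabla^nF|$ increases along a ray by at most $\int(|\nabla^nF'|+|\mathcal E_n|)$.

Differentiating the equation $\partial_t\phi+\frac12|\nabla\phi|^2=0$ a total of $n\geq3$ times gives an identity with the same left side, for $F=\phi$. Its right side involves only the curvature, its derivatives, and derivatives of $\phi$ of order less than $n$. Starting from \eqref{e:hess}, induction yields $|\nabla^n\phi|\leq C(1+t)^{C_n}$, with $C_n$ depending only on $n$. Recall that $t_*\leq1/r$. A second induction shows that, for fixed $N$,
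\begin{equation}\label{e:amp}
|u_j|=\cO(r^{-*})\quad(j\leq N),\qquad|e^\Theta\Delta(e^{-\Theta}u_N)|=\cO(r^{-*}).
\end{equation}
This uses a number of derivatives of $g$ that depends only on $N$.

\subsection{Proof of Proposition \ref{p:disp}}

Take $A_0=8(d+2)/(a\ell)$, and let
$$\Psi(t,x)=\sum_{\tilde x}\widetilde\Psi(t,\tilde x),$$
the sum being over the lifts $\tilde x$ of $x$. By volume comparison, there are at most $C\hbar^{-N_0}$ nonzero terms, with $N_0$ structural. We choose $N=N_0+d+2$. By \eqref{e:resid}, \eqref{e:decay}, \eqref{e:amp} and Duhamel's formula,
$$\|U_{z^{m-1}}\cdots U_{z^0}\Psi(\ell)-\Psi(t_*)\|\leq\hbar^{d+1}.$$

The terms of $\Psi(t_*,x)$ correspond to geodesic arcs from $y$ to $x$ with length in $[t_*/2,2t_*]$. Each term is bounded by $Ce^{-\operatorname{Re}\Theta}$. If the arc is not trapped, then between the times $\ell$ and $t_*$ it spends a time at least $cr$ in a ball $B(x_k,r)$ with $k\notin E$. In that ball $\operatorname{Im}W\leq-r^{-2}$, so $\operatorname{Re}\Theta\geq c/r\geq(\log\hbar)^2$. These arcs contribute $\cO(\hbar^\infty)$ in total. By Lemma \ref{l:count} and \eqref{e:decay}, the trapped arcs contribute at most
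$$Ct_*\Gamma^{24}e^{at_*/8}e^{-am\ell/4}\leq Cm\,\Gamma^{24}\hbar^{d+2}\leq\hbar^{d+1}.$$
Hence $\|U_{z^{m-1}}\cdots U_{z^0}\Psi(\ell)\|\leq C\hbar^{d+1}$, uniformly in $y$.

Finally, $\hbar^{-d/2}\Psi(\ell)$ is the function \eqref{e:VV}. Given a unit vector $v$, write $\chi(H)v=U(\ell)\chi(H)u$ with $u=U(-\ell)v$, and integrate in $y$ against $u$. We obtain
$$\|U_{z^{m-1}}\cdots U_{z^0}\chi(H)v\|\leq C\hbar+C\hbar^{d/2+1}\|u\|_{L^1}\leq C\hbar,$$
which proves the proposition.

\end{document}
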